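\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\N}{\mathrm N}
\newcommand{\fr}{\mathfrak}
\newcommand{\pp}{\fr p}
\newcommand{\ww}{\fr w}
\newcommand{\fA}{\fr A}
\newcommand{\fB}{\fr B}
\newcommand{\fC}{\fr C}
\newcommand{\fD}{\fr D}
\newcommand{\fP}{\fr P}
\newcommand{\fR}{\fr R}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bg}{\boldsymbol\gamma}
\newcommand{\bz}{\boldsymbol\zeta}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}

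\begin{document}

\title{Prime values of binary cubic forms over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Heath-Brown proved that $x^3+2y^3$ represents infinitely many primes, and with
Moroz he treated all irreducible binary cubic forms over $\Z$. We show that over
every number field such a form takes prime values with the frequency predicted
by Bateman and Horn, in any residue class and any archimedean region. This
settles the homogeneous Schinzel hypothesis for one cubic form over all number
fields. We also prove Chowla's conjecture for these forms, a result due to
Helfgott over $\Q$. Both theorems rest on an estimate for bilinear sums over
pairs of orthogonal vectors in three dimensions.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The purpose of this paper is to count the prime values that an irreducible
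binary cubic form takes on the integers of a number field.

\subsection{Prime values of binary forms}
The conjecture of Bateman and Horn~\cite{BH} predicts how often an irreducible
polynomial is prime. That of Chowla~\cite{Ch} predicts that its values have an
even number of prime factors half of the time. For irreducible binary forms over
$\Z$ of degree at most $2$ both statements are classical. A cubic form takes only
about $T^{2/3}$ values up to $T$, and a sieve by itself cannot find primes among
them.

After Friedlander and Iwaniec~\cite{FI} had overcome the parity problem for
$x^2+y^4$, Heath-Brown~\cite{HB} did so for $x^3+2y^3$. Heath-Brown and
Moroz~\cite{HM1,HM2} extended his theorem to all irreducible cubic forms and to
residue classes, and Helfgott~\cite{He} obtained Chowla's conjecture for the same
forms. Later developments include Maynard's work~\cite{Ma} on incomplete norm
forms, and that of Green and Sawhney~\cite{GS} and of Achenjang and
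Woo~\cite{AW} on a quadratic form accompanied by linear forms. All these results
have $\Q$ as their ground field.

\subsection{Number fields}
Applications to rational points usually call for an arbitrary ground field. The
input used in the fibration method is the homogeneous Schinzel hypothesis, called
$(\mathrm{HH}_1)$ by Harpaz and Wittenberg~\cite[\S9]{HW}. For a single form of
degree at most $2$ it comes down to the equidistribution of prime elements, which
goes back to Hecke and Mitsui~\cite{Mi}. Kai~\cite{K2} proved it for systems of
linear forms by extending the Green--Tao--Ziegler theorem to number fields, and
Koymans and Pagano~\cite{KP} used his result to resolve Hilbert's tenth problem
for rings of integers. To our knowledge, the case of an irreducible cubic form has
remained open over every number field other than $\Q$.

\subsection{Statement of the results}
Let $K$ be a number field of degree $m$ with ring of integers $\OO$, and let
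$\kappa_K$ be the residue of its zeta function at $1$. We normalise the measure
on $K_\infty=K\otimes\R$ so that $\OO$ has covolume $1$. Let $F\in\OO[s,t]$ be a
cubic form that is irreducible over $K$, and let $\nu(\pp)$ be the number of its
zeros in $(\OO/\pp)^2$. A \emph{region} is a bounded subset of $K_\infty^2$ whose
boundary has measure zero.

A residue class $\mathcal C=\bx_0+\ww\OO^2$ is \emph{admissible} if, for each
$\pp\mid\ww$, the valuation $v_\pp(F(\bx))$ is finite and constant on
$\mathcal C$. The choice $\ww=\OO$ is allowed. For such a class we put
\[
\fr f=\prod_{\pp\mid\ww}\pp^{v_\pp(F(\bx_0))},\qquad
\fr S=\prod_{\pp\mid\ww}\Big(1-\frac1{\N\pp}\Big)^{-1}
\prod_{\pp\nmid\ww}\Big(1-\frac{\nu(\pp)}{\N\pp^2}\Big)
\Big(1-\frac1{\N\pp}\Big)^{-1}.
\]
When ordered by norm, the product converges by the prime ideal theorem. It is
positive unless $F$ vanishes on all of $(\OO/\pp)^2$ for some $\pp\nmid\ww$.

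\begin{theorem}\label{t:prime}
For every admissible class $\mathcal C$ and every region $\mathcal D$ we have, as
$X\to\infty$,
\[
\#\{\bx\in\mathcal C\cap X^{1/m}\mathcal D:\ F(\bx)\fr f^{-1}\text{ is a prime ideal}\}
=\Big(\frac{\fr S\vol\mathcal D}{\kappa_K\N\ww^2}+o(1)\Big)\frac{X^2}{3\log X}.
\]
\end{theorem}

Let $\lambda_K$ and $\mu_K$ be the Liouville and M\"obius functions on ideals,
both taken to vanish at $0$.

\begin{theorem}\label{t:chowla}
For every residue class $\mathcal C$ and every region $\mathcal D$ we have
\[
\sum_{\bx\in\mathcal C\cap X^{1/m}\mathcal D}\lambda_K(F(\bx))=o(X^2),\qquad
\sum_{\bx\in\mathcal C\cap X^{1/m}\mathcal D}\mu_K(F(\bx))=o(X^2).
\]
\end{theorem}

We do not quantify the error terms. For $K=\Q$, explicit ones are found in the
papers cited above.

\begin{corollary}\label{c:main}
Let $K$ be any number field.
\begin{enumerate}
\item Infinitely many non-associate prime elements of $\OO$ are sums of three
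cubes in $\OO$.
\item If $F$ has no fixed prime divisor, then the form $N_{K/\Q}F$, of degree $3m$
in $2m$ integer variables, represents infinitely many rational primes up to sign.
The formula of Theorem~\ref{t:prime}, with $\ww=\OO$, counts these
representations.
\item Hypothesis $(\mathrm{HH}_1)$ holds for $F$. That is, let $S$ be a finite set
of places containing the infinite ones and the fixed prime divisors of $F$, and
let $\bx_w\in K_w^2$ be given for $w\in S$. Then there are $\bx\in\OO_S^2$ and a
real $Y>0$ such that $F(\bx)$ is a prime element of $\OO_S$, the point $\bx$ is
arbitrarily close to $\bx_w$ for finite $w\in S$, and $\bx/Y$ is arbitrarily
close to $\bx_w$ for infinite $w$.
\end{enumerate}
\end{corollary}

The forms in (2) are, up to a constant, incomplete norm forms in which the ratio
of variables to degree is $2/3$. For the different family studied in~\cite{Ma},
the asymptotic formula requires a ratio of at least $3/4$.

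\subsection{Plan of the paper and a bilinear estimate}
We write $\bu\cdot\bv$ for the standard bilinear form on $K_\infty^3$, and
$\langle\bu,\bv\rangle$ for its trace to $\R$. The \emph{content} $\fr c(\bu)$ of
$\bu\in K^3$ is the fractional ideal generated by its coordinates. Fix $C\ge1$.
We say that $\bu$ has \emph{type} $(\fr r,U)$ if $\fr c(\bu)=\fr r$ and
$U/C\le|\bu|_w\le CU$ at every infinite place $w$. For a function $\alpha$
supported on such vectors, put
\[
\widehat\alpha(\bz)=\sum_\bu\alpha(\bu)e(\langle\bz,\bu\rangle),\qquad
\Delta(\alpha)=\sup\frac{|\widehat\alpha(\bg+\bz/U)|}{q(1+\|\bz\|)U^{3m}},
\]
where the supremum is over integers $q\ge1$, over $\bg\in q^{-1}\OO^3$ and over
$\bz\in K_\infty^3$. Thus $\Delta(\alpha)$ sees only the major arcs.

\begin{theorem}\label{t:bil}
Let $1\le U\le W\le U^2$. Let $\alpha$ and $\beta$ be bounded by $1$ and supported
on vectors of types $(\fr r,U)$ and $(\fr r',W)$ respectively. Then
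\[
\sum_{\bu\cdot\bv=0}\alpha(\bu)\beta(\bv)\ll
(UW)^{2m}\Big(\Delta(\alpha)+\frac UW+\frac W{U^2}\Big)^{c}.
\]
Here $c>0$ depends only on $m$, and the implied constant only on
$K,\fr r,\fr r',C$.
\end{theorem}

After the preliminaries in \S\ref{s:pre}, we deduce Theorems~\ref{t:prime}
and~\ref{t:chowla} from Theorem~\ref{t:bil} in \S\ref{s:sieve}. The level of
distribution comes from Daniel's device~\cite{Da} of sorting lattices by their
shortest vector, which was carried over to number fields by Frei and
Sofos~\cite{FS}. We decompose the primes by Linnik's identity~\cite{Li}, and we
compare one factor with a sieve model as in~\cite{HB,Ma}.

Theorem~\ref{t:bil} is proved in \S\ref{s:bil}. The plan of applying Cauchy's
inequality, parametrising by a cross product and ending with the large sieve is
Heath-Brown's~\cite[\S\S11--13]{HB}. Over $K$ a cross product cannot be divided
by its greatest common divisor, and a line has infinitely many primitive vectors.
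We therefore apply Cauchy's inequality over $\mathbb P^2(K)$, with a weight that
depends only on the height. This removes the units and the class group from the
problem. The place of Farey fractions is taken by the torsion points of a torus
of dimension $3m$, whose spacing is controlled by Lemma~\ref{l:space}.

\begin{notation}
For an infinite place $w$ of $K$, we let $m_w$ be the local degree and
$|\cdot|_w$ the Euclidean norm on $K_w^n$, and we put
$\|\cdot\|=\max_w|\cdot|_w$. The absolute norm is $\N$, the divisor function is
$\tau$, and $e(x)=e^{2\pi ix}$. We write $L=K(\theta)$, where $F(\theta,1)=0$, and
we denote ideals of $L$ by capital German letters. Throughout, $X$ is large and
\[
Y=X^{1/m},\qquad\LL=\log X,\qquad\lg\fA=(\log\N\fA)/\LL.
\]
The identity for Dirichlet convolution is $\iota$. Implied constants may depend
on $K$, $F$, the class and the weight functions. The parameters
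$\eta,\eta_0,\eps,\delta$ are fixed as $X\to\infty$. Terms $o(\cdot)$, and terms
saving a power of $X$ or $\LL$, may depend on them; any other dependence on them
is displayed.
\end{notation}

\section{Preliminaries}\label{s:pre}

\subsection{Counting lattice points}

\begin{lemma}\label{l:lat}
\begin{enumerate}
\item A fractional ideal $\fr a$ of $K$ has $O(\prod_wr_w^{m_w}/\N\fr a)$ non-zero
elements $x$ with $|x|_w\le r_w$ for all $w$. Hence $\fr a\OO^2$ has
$O(r^{2m}/\N\fr a^2)$ non-zero vectors of norm at most $r$.
\item Let $\omega$ be a fixed smooth compactly supported function on $\R^n$, and
let $\Lambda$ be a lattice whose shortest non-zero vector is $\by$. For any coset
of $\Lambda$,
\[
\sum_{\bx\in\bx_1+\Lambda}\omega(\bx/Y)=\frac{Y^n\int\omega}{\det\Lambda}
+O\big(1+(Y/\|\by\|)^{n-1}\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), put $R=\prod r_w^{m_w}/\N\fr a$. Non-zero elements of $\fr a$ have norm
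at least $\N\fr a$, so there are none in the box if $R<1$. Otherwise cover the box
by $O(R)$ translates of its dilate by $(3R^{1/m})^{-1}$. Each contains at most one
element of $\fr a$.

For (2), let $\lambda_1\le\dots\le\lambda_n$ be the successive minima, whose
product is $\asymp\det\Lambda$. If $\lambda_n\le Y$, there is a fundamental cell
of diameter $O(\lambda_n)$, and comparison with the integral gives the error
$O(\lambda_nY^{n-1}/\det\Lambda)$. If $\lambda_n>Y$, both the sum and the main
term are $O(\prod_{i<n}(1+Y/\lambda_i))$.
\end{proof}

For non-zero $\by\in K^3$ put $P(\by)=\prod_w|\by|_w^{m_w}$. Then
$H(\by)=P(\by)/\N\fr c(\by)\ge1$ is the usual height on $\mathbb P^2(K)$.

\begin{lemma}\label{l:ht}
Let $\by\in K^3$ be non-zero and let $\fr r$ be a fixed fractional ideal.
\begin{enumerate}
\item For any $\fr a$, the number of non-zero $\bu\in K\by\cap\fr a\OO^3$ with
$|\bu|_w\le r_w$ for all $w$ is $O(\prod_wr_w^{m_w}/(H(\by)\N\fr a))$.
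\item If $\by^\perp\cap\fr r\OO^3$ contains two non-parallel vectors of norm
$O(R)$, then it contains $O(R^{2m}/H(\by))$ vectors of norm $O(R)$.
\item A point of $\mathbb P^2(K)$ of height at most $T$ has a representative in
$\OO^3$ of norm $O(T^{1/m})$. There are $O(T^3)$ such points.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is Lemma~\ref{l:lat}(1) for the ideal $\fr a\fr c(\by)^{-1}$. In (2), the
map $\bu\mapsto\bu\cdot\by$ sends $\fr r\OO^3$ onto $\fr r\fr c(\by)$ and has
Jacobian $\asymp P(\by)$. Its kernel therefore has covolume $\asymp H(\by)$.
Multiplying the two vectors by an integral basis shows that all $2m$ successive
minima are $O(R)$, and (2) follows. For (3), scale the point so that its content
is one of finitely many integral ideals, and balance the sizes at the infinite
places by a unit.
\end{proof}

\subsection{Functions supported on rough ideals}
The \emph{size} of a unitary Hecke character $\chi$ of $L$ is the maximum of the
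norm of its modulus and the absolute values of its archimedean parameters. Put
$\delta_\chi=1$ if $\chi$ is induced by $\N^{it}$ for some real $t$, and
$\delta_\chi=0$ otherwise. We use the Siegel--Walfisz theorem for Hecke characters
(\cite{Mi}; see also \cite[Theorem~1.9]{We} and~\cite{K1}). It states that for
all $A,B>0$ and all $\chi$ of size at most $(\log x)^B$,
\begin{equation}\label{e:sw}
\sum_{\N\fP\le x}\chi(\fP)=\delta_\chi\int_2^x\frac{y^{it}\,dy}{\log y}
+O_{A,B}\big(x(\log x)^{-A}\big).
\end{equation}

An ideal of $\OO_L$ is \emph{$\eta$-rough} if it is coprime to all primes $\pp$ of
$K$ with $\N\pp<X^\eta$. We only consider ideals of norm at most $X^4$, so an
$\eta$-rough ideal has at most $4/\eta$ prime factors.

Let $f$ be a real function on ideals, depending on $X$. We call $f$
\emph{regular} if it is bounded, is supported on $\eta$-rough ideals other than
$\OO_L$ for some fixed $\eta>0$, and satisfies
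\begin{equation}\label{e:reg}
\sum_{\N\fA\le x}f(\fA)\chi(\fA)
=\frac{\delta_\chi}{\LL}\int_1^xy^{it}\varphi_f\Big(\frac{\log y}\LL\Big)dy
+O_{A,B}(x\LL^{-A})
\end{equation}
for all $A,B>0$, all $x\le X^4$ and all $\chi$ of size at most $\LL^B$. Here the
\emph{density} $\varphi_f$ is required to be independent of $X$, right-continuous,
of bounded variation, and zero on $(-\infty,\eta)$.

Partial summation gives, for any $\psi$ of bounded variation,
\begin{equation}\label{e:mean}
\sum_\fA\frac{f(\fA)\psi(\lg\fA)}{\N\fA}=\int_0^4\varphi_f\psi
+O\big((\sup|\psi|+\operatorname{Var}\psi)\LL^{-2}\big).
\end{equation}
Hence the density is unique. Moreover, an inequality between regular functions
that holds when $\lg\fA$ is in an open interval holds for their densities on that
interval.

There are $O(xX^{-\eta})$ ideals of norm at most $x$ that are $\eta$-rough and
whose relative norm to $K$ is not square-free. Bounded changes on these ideals
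affect neither regularity nor the density.

Let $\varpi$ be Buchstab's function. It vanishes on $r<1$, and for $r\ge1$ it is
defined by $r\varpi(r)=1+\int_0^{r-1}\varpi$. In the latter range it is well known
that
\begin{equation}\label{e:buch}
\tfrac12\le\varpi(r)\le1,\qquad\varpi(r)=e^{-\gamma}+O(e^{-r}).
\end{equation}

\begin{lemma}\label{l:reg}
Linear combinations of regular functions are regular. If $f,g$ are regular and
$\psi$ is fixed and of bounded variation, then $f\cdot(\psi\circ\lg)$ and $f*g$
are regular, with densities $\psi\varphi_f$ (almost everywhere) and
$\varphi_f*\varphi_g$. The indicator functions $\pi_\eta$ of the $\eta$-rough
primes and $\rho_\eta$ of the $\eta$-rough ideals other than $\OO_L$ are regular,
with densities $\mathbf 1_{r\ge\eta}/r$ and $\eta^{-1}\varpi(r/\eta)$.
\end{lemma}

\begin{proof}
Multiplication by $\psi\circ\lg$ is handled by partial summation. For $f*g$, apply
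\eqref{e:reg} to $g$, exchange the sum and the integral, and apply it to $f$. This
loses only a factor $\LL$. The claim for $\pi_\eta$ is \eqref{e:sw}, since primes
of higher degree are negligible. On square-free ideals we have
$\rho_\eta=\sum_{k\ge1}\pi_\eta^{*k}/k!$, a finite sum. Its density
$\varphi=\sum_k(\mathbf 1_{r\ge\eta}/r)^{*k}/k!$ satisfies
$r\varphi=\mathbf 1_{r\ge\eta}+\mathbf 1_{r\ge\eta}*\varphi$, which is Buchstab's
equation after rescaling.
\end{proof}

\begin{lemma}\label{l:twist}
Let $f$ be regular of density zero. Fix $A,B>0$, an ideal $\fC$, and a smooth
compactly supported function $k$ on $L_\infty^\times$. Let $1\le U^{3m}\le X^2$,
let $q\le\LL^B$ be a positive integer, let $u_0\in\fC$, and let $l$ be a real
linear form on $L_\infty$ of norm at most $\LL^B$. Then
\[
\sum_{u\in u_0+q\fC}f(u\fC^{-1})\,k(u/U)\,e(l(u)/U)\ll U^{3m}\LL^{-A}.
\]
\end{lemma}

\begin{proof}
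The sum vanishes unless $u_0\fC^{-1}$ is coprime to $q$, and we may take
$u_0\ne0$. Fix $T>1$ so large that the norms of the points in the support of $k$
lie in an interval $J=[j_0,j_0T^{3m})$. Let $G$ be the compact quotient of
$(\OO_L/q)^\times\times L_\infty^\times$ by the subgroup generated by
$\OO_L^\times$ and $(1,T)$. Let $\widetilde k$ be the function on $G$ obtained by
periodising $(r,x)\mapsto\mathbf 1_{r=1}k(x)e(l(x))$. Our sum is
$\sum f(\fA)\widetilde k(u/u_0,u/U)$, taken over the ideals $\fA=u\fC^{-1}$ with
$\N(\fA\fC)\in U^{3m}J$.

Expand $\widetilde k$ in characters of $G$. There are $O((qR)^{O(1)})$ characters
with archimedean parameters at most $R$. By integration by parts, those with
parameters of order $R$ have coefficients $O_j((\LL^B/R)^j)$ for every $j\ge0$.
We may therefore discard those with $R>\LL^{B+1}$. On the ideal class of
$\fC^{-1}$, each remaining character agrees, up to a constant of modulus $1$, with
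a Hecke character modulo $q$ of size $\LL^{O(B+1)}$. We detect the class by
characters of the class group and apply \eqref{e:reg}.
\end{proof}

\section{Proof of Theorems~\ref{t:prime} and~\ref{t:chowla}}\label{s:sieve}

Theorem~\ref{t:bil} is taken for granted until \S\ref{s:bil}.

\subsection{First reductions}
For $\bx=(s,t)$ put $\xi(\bx)=s-\theta t$, so that
$F(\bx)=F(1,0)N_{L/K}\xi(\bx)$. The number $F(1,0)\xi(\bx)$ is integral for
$\bx\in\OO^2$, and an ideal of $\OO_L$ has $O(\LL^{3m})$ generators whose
conjugates are $O(Y)$. Hence, uniformly in $\pp$,
\begin{equation}\label{e:mult}
\#\{\bx\in\OO^2:\ \|\bx\|\ll Y,\ F(\bx)\fr f^{-1}=\pp\}\ll\LL^{3m}.
\end{equation}

Split an admissible class into classes modulo a multiple of $\ww$, and drop those
on which $F$ vanishes modulo a new prime. The dropped classes are negligible in
Theorem~\ref{t:prime} by \eqref{e:mult}, and the main terms of the others add up
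to the original one. We may thus assume that $6F(1,0)\operatorname{disc}F$ divides
$\ww$. Every $\pp\nmid\ww$ is then unramified in $L$, and
$\OO_L\otimes\OO_\pp=\OO_\pp[\theta]$.

By admissibility, $v_\fP(\xi(\bx))$ is bounded on the class for each
$\fP\mid\ww$. After replacing $\ww$ by a power we may assume that it is constant.
We call such a class \emph{prepared}. On it we have
\[
\xi(\bx)\OO_L=\fr J\,\fA(\bx),\qquad N_{L/K}\fA(\bx)=F(\bx)\fr f^{-1},
\]
where $\fr J$ is fixed and supported above $\ww$, and $\fA(\bx)$ is integral and
coprime to $\ww$.

Let $\omega\ge0$ be a non-zero smooth compactly supported function on
$K_\infty^2$. Define
\[
a(\fA)=\sum_{\bx\in\mathcal C,\ \fA(\bx)=\fA}\omega(\bx/Y),\qquad
S(f)=\sum_\fA a(\fA)f(\fA),
\]
\[
\mathcal X=\frac{X^2\int\omega}{\N\ww^2},\qquad
\mathcal M=\frac{\fr S\mathcal X}{\kappa_K\LL},\qquad
V_\eta=\prod_{\pp\nmid\ww,\ \N\pp<X^\eta}\Big(1-\frac{\nu(\pp)}{\N\pp^2}\Big).
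\]
Mertens' theorem for $K$ gives
\begin{equation}\label{e:mertens}
\mathcal XV_\eta\sim e^{-\gamma}\eta^{-1}\mathcal M.
\end{equation}
Except in Lemma~\ref{l:I}, we assume that $F$ vanishes at no infinite place on the
support of $\omega$. Then $a$ is supported on $\N\fA\asymp X^3$.

\subsection{Type I sums}
Let $\mathcal S_\eta$ be the set of ideals of $\OO_L$ whose relative norm is a
square-free product of primes $\pp\nmid\ww$ with $\N\pp<X^\eta$. Let
$\mathcal B_\eta$ be the set of products $\fB=\fD\fR$ with $\fD\in\mathcal S_\eta$
and $\fR$ an $\eta$-rough ideal. For these ideals, and for functions $c$ on
$\mathcal S_\eta$, put
\[
h(\fD)=\prod_{\pp\mid N_{L/K}\fD}\frac{(1-1/\N\pp)^2}{1-\nu(\pp)/\N\pp^2},\qquad
\|c\|=\sum_\fD\frac{|c(\fD)|h(\fD)}{\N\fD},\qquad
T_\eta(\fB)=\sum_{\fA\ \eta\text{-rough}}a(\fA\fB).
\]
Since $h(\fP)=1+O(1/\N\fP)$, we have $\sum_{\N\fD\le y}h(\fD)\ll y$. Mertens'
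theorem gives $\|c\|\ll\eta\LL$ if $|c|\le1$, and shows that
$\sum1/\N\fR\ll1/\eta$ over the $\eta$-rough ideals.

\begin{lemma}\label{l:I}
Let $0<\eta\le\delta<1$. For $\fB=\fD\fR\in\mathcal B_\eta$ we have
\[
T_\eta(\fB)=\big(1+O(e^{-\delta/\eta})\big)\mathcal XV_\eta\frac{h(\fD)}{\N\fB}+E(\fB),
\]
where $\sum_{\lg\fB\le2-2\delta}|E(\fB)|\ll X^{2-c_1}$ for some
$c_1=c_1(\eta,\delta)>0$.
\end{lemma}

\begin{proof}
Let $\Lambda_\fB$ be the $\OO$-module of all $\bx\in\OO^2$ with
$v_\fP(\xi(\bx))\ge v_\fP(\fB)$ for every $\fP\mid\fB$. Its index $I(\fB)$ is at
most $\N\fB$. The factor of $I(\fB)$ at $\pp$ is $\N\pp$ if $\pp$ divides
$N_{L/K}\fB$ exactly once, and is at least $\N\pp^2$ if $\pp^2$ divides it. Indeed,
in the second case either $\OO/\pp^2$ embeds in the $\pp$-part of $\OO_L/\fB$, or
$1$ and $\theta$ are linearly independent there over $\OO/\pp$.

We sift $\mathcal C\cap\Lambda_\fB$ by the primes $\pp\nmid\ww$ with
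$\N\pp<X^\eta$, removing $\bx$ when $\pp$ divides $F(\bx)/N_{L/K}\fB$. In the plane
$\Lambda_\fB/\pp\Lambda_\fB$, the removed set is the union of the origin and at
most three lines. Let $g(\pp)$ be its density. If $\pp\nmid N_{L/K}\fD$, then
$g(\pp)=\nu(\pp)/\N\pp^2$. Otherwise $F$ factors over $\OO_\pp$ as a linear form,
which is divisible by $\pp$ on $\Lambda_\fB$, times a quadratic form, which is
congruent there to a unit multiple of $t^2$. Exactly two lines are then removed,
and $1-g(\pp)=(1-1/\N\pp)^2$. Thus $\prod(1-g(\pp))=V_\eta h(\fD)$.

Let $\fr d$ be a square-free product of sifting primes, and let $\eps_1>0$. By
inclusion--exclusion, the condition of being removed by every $\pp\mid\fr d$ is a
linear combination of indicator functions of lattices, with coefficients of total
size $O(X^{\eps_1})$. Each of these lattices lies in $\fr e\Lambda_\fB$ for some
$\fr e\mid\fr d$, has index $\N(\fr e\fr d)$ in $\Lambda_\fB$, and consists of
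vectors with $\fr d\mid F(\bx)$. Intersect them with $\ww\OO^2$, and let $\by$ be
the shortest non-zero vector in any of them. By Lemma~\ref{l:lat}(2), the weighted
number of $\bx\in\mathcal C\cap\Lambda_\fB$ removed by every $\pp\mid\fr d$ is
\[
\frac{\mathcal Xg(\fr d)}{I(\fB)}+r(\fB,\fr d),\qquad
r(\fB,\fr d)\ll X^{\eps_1}\big(1+(Y/\|\by\|)^{2m-1}\big).
\]

Now let $\lg\fB\le2-2\delta$ and $\N\fr d\le X^\delta$, and put $D=X^{2-\delta}$.
Then $\by\in\fr e\OO^2$ and $\|\by\|\ll(D\N\fr e)^{1/2m}$ for some $\fr e$. As $F$
is irreducible, $F(\by)\ne0$. Hence $\by$ determines $\fB$ and $\fr d$ up to
$O(X^{\eps_1})$ choices. Lemma~\ref{l:lat}(1) now gives
\[
\sum_{\fB,\fr d}|r(\fB,\fr d)|\ll X^{2\eps_1}\Big(D+Y^{2m-1}
\sum_{\fr e}\frac{(D\N\fr e)^{1/2m}}{\N\fr e^2}\Big)\ll X^{2-\delta/2m+2\eps_1}.
\]

We have $g(\pp)\le3/\N\pp\le3/5$. The fundamental lemma
(\cite[Lemma~6.3]{IK}; see~\cite{Co} for the sieve on ideals) provides upper and
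lower sieve weights $\lambda^\pm_{\fr d}\in[-1,1]$, supported on
$\N\fr d\le X^\delta$, such that
$\sum\lambda_{\fr d}^\pm g(\fr d)=(1+O(e^{-\delta/\eta}))\prod(1-g(\pp))$. This
proves the lemma with $I(\fB)=\N\fD\,I(\fR)$ in place of $\N\fB$.

The two differ only if $N_{L/K}\fR$ is not square-free. By the description of the
local factors, and because $\fR$ has $O_\eta(1)$ prime factors, the sum of
$1/I(\fR)$ over these $\fR$ is $O(X^{-\eta})$. They can be absorbed into $E(\fB)$.
\end{proof}

\subsection{Type II sums}
For $0<\eps<1/100$ put $J_\eps=[1+\eps,\frac32-\eps]$.

\begin{lemma}\label{l:II0}
Let $f$ be regular of density zero and supported on $\eta$-rough ideals with
$\lg\fA\in J_\eps$. Let $g$ be bounded and supported on $\mathcal B_\eta$. Then
$S(f*g)\ll X^2\LL^{-2}$.
\end{lemma}

\begin{proof}
Delete from both supports all multiples of ideals $\pp\OO_L$. Only primes with
$\N\pp\ge X^\eta$ occur, so $f$ keeps density zero. The points $\bx$ affected lie
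in $\pp\OO^2$ and carry $O(1)$ terms each. Thus $S(f*g)$ changes by
$O(X^{2-\eta})$.

The group $2^\Z\OO_L^\times$ is discrete and cocompact in $L_\infty^\times$. Choose
a smooth compactly supported $k\ge0$ whose translates under it sum to $1$. View
$\omega$ through $\xi$ as a function on $K_\infty+K_\infty\theta$, and extend it to
a smooth compactly supported function on $L_\infty^\times$. Let $\fC$ run over
fixed representatives of the ideal classes of $L$, and $U$ over the powers of $2$.
Then
\[
S(f*g)=\sum_{\fC,U}\ \sum_{\substack{u\in\fC,\ v\in\fr J\fC^{-1}\\uv\in\xi(\mathcal C)}}
f(u\fC^{-1})\,k(u/U)\,g(v\fC\fr J^{-1})\,\omega(uv/Y).
\]
Only $O(\LL)$ values of $U$ occur, and they satisfy
$X^{1+\eps}\ll U^{3m}\ll X^{3/2-\eps}$. With $W=Y/U$, it follows that
\[
U/W+W/U^2\ll X^{-2\eps/3m}.
\]
Both $u/U$ and $v/W$ are confined to fixed compact subsets of $L_\infty^\times$.

The coefficient of $\theta^2$ in $uv$ is a bilinear form in $u$ and $v$, and it is
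unimodular on $\OO_\pp[\theta]$ for $\pp\nmid\ww$. Let $\bu$ be the coordinate
vector of $u$ in the basis $1,\theta,\theta^2$, and $\bv$ that of $v$ in the dual
basis. Then $uv\in K+K\theta$ if and only if $\bu\cdot\bv=0$. By the first
paragraph, $\bu$ and $\bv$ are primitive at all primes outside a fixed finite set.
Above the primes in that set, the valuations of $u$ and $v$ are bounded.

Split $u$ and $v$ into classes modulo $q_0\fC$ and $q_0\fr J\fC^{-1}$, for a
sufficiently divisible fixed integer $q_0$. On each pair of classes, $\bu$ and
$\bv$ have types $(\fr r,U)$ and $(\fr r',W)$, with $\fr r,\fr r'$ from a fixed
finite set. Moreover, the condition $uv\in\xi(\mathcal C)$ is there either empty
or equivalent to $\bu\cdot\bv=0$.

By Fourier inversion on the two compact sets,
\[
\omega(uv/Y)=\iint\Omega(\bz,\bz')\,
e\big(\langle\bz,\bu\rangle/U+\langle\bz',\bv\rangle/W\big)\,d\bz\,d\bz'
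\]
for a fixed Schwartz function $\Omega$. We are left with sums as in
Theorem~\ref{t:bil}, in which $\alpha$ is the restriction of
$f(u\fC^{-1})k(u/U)e(\langle\bz,\bu\rangle/U)$ to a class modulo $q_0\fC$.

We claim that $\Delta(\alpha)\ll(1+\|\bz\|)\LL^{-A}$ for every $A$. Consider a
frequency $\bg+\bz_1/U$ with $\bg\in q^{-1}\OO^3$. If $q$ or $\|\bz+\bz_1\|$
exceeds $\LL^A$, the bound $\widehat\alpha\ll U^{3m}$ suffices. Otherwise we split
into classes modulo a fixed multiple of $q$ and use Lemma~\ref{l:twist}. This
proves the claim. Theorem~\ref{t:bil}, with $A$ large, completes the proof.
\end{proof}

\begin{lemma}\label{l:II}
Let $0<\eta_0\le\eps/4$. Let $f,g$ be regular, bounded by $M$ and supported on
$\eta_0$-rough ideals, and suppose that $f$ is supported on $\lg\fA\in J_\eps$. For
any $c:\mathcal S_{\eta_0}\to[-1,1]$,
\[
\frac{S(c*f*g)}{\mathcal M}=\sum_\fD\frac{c(\fD)h(\fD)}{\N\fD}
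(\varphi_f*\varphi_g)(3-\lg\fD)
+(1+\|c\|)\big(O(M^2\eta_0^{-2}e^{-\eps/4\eta_0})+o(1)\big).
\]
\end{lemma}

\begin{proof}
Let $\psi(r)=\eta_0\varphi_f(r)/\varpi(r/\eta_0)$ on $J_\eps$ and $\psi=0$
elsewhere, and put $f_0=\rho_{\eta_0}\cdot(\psi\circ\lg)$. Since
$|f|\le M\rho_{\eta_0}$, we have $|\psi|\le M$. The function $f-f_0$ has density
zero, so Lemma~\ref{l:II0} allows us to replace $f$ by $f_0$.

If $a(\fA\fB)\ne0$, then $\lg\fA=3-\lg\fB+O(1/\LL)$. Only ideals with
$\lg\fB\le2-\eps/2$ matter, and Lemma~\ref{l:I} applies to them with
$\delta=\eps/4$. We replace $\psi(\lg\fA)$ by $\psi(3-\lg\fB)$. By \eqref{e:mean},
the sum of $1/\N\fR$ over the rough ideals with $\lg\fR$ in an interval of length
$O(1/\LL)$ is $O(1/\LL)$. As $\psi$ has bounded variation, the replacement costs
$o(\mathcal M(1+\|c\|))$. What remains is
\[
\sum_{\fD,\fR}c(\fD)g(\fR)\,\psi(3-\lg\fD\fR)\,T_{\eta_0}(\fD\fR).
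\]
Insert Lemma~\ref{l:I} and \eqref{e:mertens}. The error is acceptable because
$\sum|g(\fR)|/\N\fR\ll M/\eta_0$. In the main term we sum over $\fR$ by
\eqref{e:mean}. Finally, \eqref{e:buch} gives
$e^{-\gamma}\eta_0^{-1}\psi=\varphi_f\cdot(1+O(e^{-1/\eta_0}))$, and
$|\varphi_f|,|\varphi_g|\le M/\eta_0$.
\end{proof}

\subsection{Sorting the factorisations}
Let $0<\eta\le1/10$. Write $\rho_\eta=\rho_1+\rho_2$, where $\rho_1$ is the part
supported on $\N\fA>X^2$. Let $\mu_\eta$ be the convolution inverse of
$\iota+\rho_\eta$, and let $\Pi$ be its convolution logarithm. Thus $\mu_\eta$ is
the M\"obius function of $L$ on $\eta$-rough ideals, and $\Pi$ is supported on
$\eta$-rough prime powers, with $\Pi(\fP^j)=1/j$.

We have $\iota+\rho_2=(\iota+\rho_\eta)*(\iota-\mu_\eta*\rho_1)$, and
$\rho_1*\rho_1$ vanishes on norms up to $X^4$. Taking logarithms and inverses, we
obtain two variants of Linnik's identity:
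\begin{align}
\Pi&=\mu_\eta*\rho_1+\sum_{1\le k\le4/\eta}\frac{(-1)^{k-1}}k\rho_2^{*k},\label{e:linnik}\\
\mu_\eta&=-\mu_\eta*\mu_\eta*\rho_1+\sum_{0\le k\le4/\eta}(-1)^k\rho_2^{*k}.\label{e:linnik2}
\end{align}
The terms containing $\rho_1$ are of Type I. For bounded $g$ on $\mathcal B_\eta$,
Lemma~\ref{l:I} gives
\begin{equation}\label{e:long}
S(g*\rho_1)=\mathcal XV_\eta\sum_{\N\fB\le X}\frac{g(\fB)h(\fD)}{\N\fB}
\big(1+O(e^{-1/10\eta})\big)
+O_\eta\Big(\mathcal M\sum_{\N\fB\asymp X}\frac{|g(\fB)|h(\fD)}{\N\fB}\Big)+o(\mathcal M).
\end{equation}
The next lemma deals with the other terms. Only its case $b=c=\iota$ is needed for
Theorem~\ref{t:prime}.

\begin{lemma}\label{l:sort}
Let $\eta_0\le\min(\eta,\eps/4)$ and $1\le k\le4/\eta$. Let
$c:\mathcal S_{\eta_0}\to[-1,1]$ be supported on $\lg\fD\le\eps$. Let
$b:\mathcal S_\eta\to[-1,1]$ be supported on $\eta_0$-rough ideals with
$\lg\fD\le1/4$, and suppose that $b-\iota$ is regular. Then
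$b*\rho_2^{*k}=G+R$, where $G$ is a sum of $O_{\eta,\eps}(1)$ convolutions $f*g$ as
in Lemma~\ref{l:II} with $M=O_\eta(1)$, and
\[
|S(c*R)|\le\mathcal M(1+\|c*b\|)\big(O_\eta(\eps)+o(1)\big).
\]
If $b=\iota$, then also $\varphi_R(3)=O_\eta(\eps)$.
\end{lemma}

\begin{proof}
Cut $b-\iota$ and each factor $\rho_2$ into pieces on which $\lg$ lies in an
interval of length $\eps/(k+1)$, and expand the convolution. Put a term into $G$
if the intervals of some proper subset of its factors add up to a subset of
$J_\eps$. Let $R$ be the sum of the other terms. Only the factorisation of the
$\eta$-rough part of an ideal is ambiguous, so $M$ and $R$ are $O_\eta(1)$.

Consider a factorisation that contributes to $R(\fA)$, where
$|\lg\fA-3|\le2\eps$. Every factor has $\lg\le2$, so some subproduct has
$\lg\in[1,2]$. It is either a single factor or the first partial product with
$\lg\ge1$. This subproduct or its complement has $\lg\in[1-2\eps,\frac32+2\eps]$.
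Since the term was not put into $G$, this value is within $2\eps$ of $1$ or of
$\frac32$. Therefore
\[
S(c*R)\ll_\eta\sum_{\fD_0,\fD_1}|c(\fD_0)b(\fD_1)|\sum_\fR T_\eta(\fD_0\fD_1\fR),
\]
where $\fR$ runs over the $\eta$-rough ideals for which $\lg\fR$ or $\lg\fD_1\fR$
is within $2\eps$ of $1$ or $\frac32$. For these ideals
$\sum1/\N\fR=O_\eta(\eps)$ by \eqref{e:mean}, and $\lg\fD_0\fD_1\fR\le9/5$.
Lemma~\ref{l:I} with $\delta=1/10$ gives the bound for $S(c*R)$.

If $b=\iota$, the same reasoning shows that $0\le R\ll_\eta\rho'*\rho_\eta$ for
$|\lg\fA-3|<2\eps$. Here $\rho'$ is the part of $\rho_\eta$ with $\lg$ within
$2\eps$ of $1$ or $\frac32$. Comparing densities gives $\varphi_R(3)=O_\eta(\eps)$.
\end{proof}

\subsection{Counting the primes}

\begin{proof}[Proof of Theorem~\ref{t:prime}]
All terms in \eqref{e:linnik} are regular, because
$\mu_\eta-\iota=\sum_{k\ge1}(-1)^k\rho_\eta^{*k}$ is. Apply Lemmas~\ref{l:sort}
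and~\ref{l:II} with $b=c=\iota$, and let first $\eta_0$ and then $\eps$ tend to
$0$. This gives
\[
S(\rho_2^{*k})=\mathcal M\big(\varphi_{\rho_2^{*k}}(3)+o(1)\big).
\]
Let $\varphi$ be the density of $\mu_\eta-\iota$, so that $|\varphi|\le1/\eta$. By
\eqref{e:long}, \eqref{e:mean} and \eqref{e:mertens},
\[
\frac{S(\mu_\eta*\rho_1)}{\mathcal M}=\frac{e^{-\gamma}}\eta\Big(1+\int_0^1\varphi\Big)
+O(\eta^{-2}e^{-1/10\eta})+o(1).
\]
By \eqref{e:buch}, the main term agrees, within the same error, with
\[
\varphi_{\mu_\eta*\rho_1}(3)=\frac1\eta\varpi\Big(\frac3\eta\Big)
+\frac1\eta\int_0^1\varphi(r)\varpi\Big(\frac{3-r}\eta\Big)dr.
\]
The identity \eqref{e:linnik} holds for densities as well, and
$\varphi_\Pi(3)=1/3$. Hence
\[
S(\Pi)=\mathcal M\big(\tfrac13+O(\eta^{-2}e^{-1/10\eta})+o(1)\big).
\]
There are $O(X^{3/2})$ prime powers of norm $O(X^3)$ that are not primes of
absolute degree one, and $a(\fA)\ll\LL^{3m}$. Letting $\eta\to0$, we conclude that
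\begin{equation}\label{e:smooth}
\sum_{\bx\in\mathcal C,\ F(\bx)\fr f^{-1}\text{ prime}}\omega(\bx/Y)\sim\frac{\mathcal M}3.
\end{equation}

Without the restriction on the support of $\omega$, the left-hand side is still
$\ll(\int\omega+o(1))X^2/\LL$, with an implied constant independent of $\omega$.
This follows from Lemma~\ref{l:I} with $\fB=\OO_L$ and $\eta=\delta=1/10$, and from
\eqref{e:mult} for the small primes. The boundary of $\mathcal D$ and the set
where $F$ vanishes at some infinite place are closed null sets. We can therefore
choose $\omega\le\mathbf 1_{\mathcal D}\le\omega+\omega'$, where $\omega$ is zero
or satisfies \eqref{e:smooth}, and $\int\omega'$ is as small as we please. The
theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:main}]
For (1), take a rational prime $p>3$ that is unramified in $K$, and put $j=p-1$.
Then $p$ divides $1+j^3$ exactly once, so $F=s^3+t^3+(jt)^3$ is irreducible over
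$K$. It has no fixed prime divisor, since $F(1,0)=1$. Now use
Theorem~\ref{t:prime} and \eqref{e:mult}. Part (2) follows in the same way,
because only $O(X^{3/2})$ primes of norm $O(X^3)$ have absolute degree above one.

For (3), we may assume that all $F(\bx_w)$ are non-zero. Choose an $S$-unit $d$
such that $d\bx_w$ is integral at the finite places $w\in S$. Let $\ww$ be a high
power of the product of these places, and let $\mathcal C$ be the class that
approximates the $d\bx_w$. It is admissible, and $\fr S>0$. Apply
Theorem~\ref{t:prime} to a small ball about $(d\bx_w)_{w\mid\infty}$, and divide
the resulting point by $d$.
\end{proof}

\subsection{The parity of the number of prime factors}

\begin{proof}[Proof of Theorem~\ref{t:chowla}]
Put $\mu^\flat=\mu_K\circ N_{L/K}$. We first show that $S(\mu^\flat)=o(X^2)$ on any
prepared class.

Let $c$ be the restriction of $\mu^\flat$ to the ideals of $\mathcal S_{\eta_0}$
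with $\lg\le\eps$. Let $b$ be its restriction to the $\eta_0$-rough ideals of
$\mathcal S_\eta$ with $\lg\le1/4$. On ideals with square-free relative norm,
$b-\iota$ is a truncation of $\sum_{j\ge1}(\pi_\eta-\pi_{\eta_0})^{*j}/j!$, so it is
regular.

The numbers $\mu^\flat(\fA(\bx))$ and $(c*b*\mu_\eta)(\fA(\bx))$ are both bounded
by $1$. They agree unless one of the two truncations takes effect, or
$\bx\in\pp\OO^2$ for some $\pp$ with $\N\pp\ge X^\eta$. By Lemma~\ref{l:lat}(1), a
prime with $\N\pp\le X$ divides $F(\bx)$ for $O(X^2/\N\pp)$ of our points. The mean
of $\sum_{\pp\mid F(\bx),\,\N\pp<X^\eta}\log\N\pp$ is therefore $O(\eta\LL)$, and
likewise with $\eta_0$. By Markov's inequality,
\begin{equation}\label{e:trunc}
S(\mu^\flat)=S(c*b*\mu_\eta)+O\big((\eta+\eta_0/\eps)X^2\big)+o(X^2).
\end{equation}

Next we claim that, uniformly in $y$,
\begin{equation}\label{e:bounded}
\sum_{\N\fD\le y}\frac{c(\fD)h(\fD)}{\N\fD}\ll1.
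\end{equation}
Let $\mu'$ be the M\"obius function of $L$ restricted to products of the primes in
$\mathcal S_{\eta_0}$. Comparing Euler factors, we see that
$\mu^\flat h\mathbf 1_{\mathcal S_{\eta_0}}=\mu'*j$ with
$\sum|j(\fD)|/\N\fD\ll1$. It remains to bound $\sum_{\N\fD\le y}\mu'(\fD)/\N\fD$.
As in~\cite{Ta}, this follows on summing $0\le\mu'*1\le1$ over norms up to $y$,
since $L$ has $\kappa_Ly+O(y^{1-1/3m})$ ideals of norm at most $y$.

Insert \eqref{e:linnik2} into \eqref{e:trunc}. In \eqref{e:long} with
$g=c*b*\mu_\eta*\mu_\eta$, we sum first over the argument of $c$. By
\eqref{e:bounded} the main term is $O(X^2/\LL)$, and so is the term with
$\N\fB\asymp X$. Hence
\[
S(c*b*\mu_\eta*\mu_\eta*\rho_1)\ll\eta^{-2}e^{-1/10\eta}X^2+o(X^2).
\]
The term $k=0$ contributes nothing. To the others we apply Lemmas~\ref{l:sort}
and~\ref{l:II}, noting that $\|c\|,\|c*b\|\ll\LL$. The sum over $\fD$ in
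Lemma~\ref{l:II} is bounded as $X\to\infty$, by \eqref{e:bounded} and partial
summation. Altogether,
\[
\limsup_{X\to\infty}\frac{|S(\mu^\flat)|}{X^2}\ll\eta+\eta^{-2}e^{-1/10\eta}
+O_\eta(\eps)+O_{\eta,\eps}\big(\eta_0+\eta_0^{-2}e^{-\eps/4\eta_0}\big).
\]
Letting $\eta_0$, $\eps$ and $\eta$ tend to $0$ in this order gives
$S(\mu^\flat)=o(X^2)$.

Now let $z$ be large and fixed. We bound the number of non-zero $\bx$ with
$\|\bx\|\ll Y$ and $\pp^2\mid F(\bx)$ for some $\pp$ with $\N\pp>z$. Here
$\N\pp\ll X^{3/2}$, and $\bx$ lies in $\pp\OO^2$ or in a lattice $\Lambda_{\fP^2}$
of index $\N\pp^2$. There are $O(X^{3/2})$ lattices of the second kind, and a given
vector is the shortest in $O(\LL)$ of them. Apply Lemma~\ref{l:lat}, treating
separately the lattices whose shortest vector has norm above and below $X^{3/4m}$.
The number of our $\bx$ is then $O(X^2/z+X^{2-1/4m}\LL)$.

All but a proportion $1/z$ of $\mathcal C$ is covered by prepared classes to a
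common modulus that is divisible by every $\pp$ with $\N\pp\le z$. On each of
them, apart from the points just counted,
\[
\lambda_K(F(\bx))=\lambda_K(\fr f)\mu^\flat(\fA(\bx)),\qquad
\mu_K(F(\bx))=\mu_K(\fr f)\mu^\flat(\fA(\bx)).
\]
We finish by approximating $\mathbf 1_{\mathcal D}$ by weights $\omega$ and letting
$z\to\infty$.
\end{proof}

\section{Proof of Theorem~\ref{t:bil}: Sums over orthogonal vectors}\label{s:bil}

Put $\vartheta=\Delta(\alpha)+U/W+W/U^2$, and let $B$ be the sum in the theorem.
The letter $\bu$, with or without an index, denotes a vector of type $(\fr r,U)$.
There are $O(U^{3m})$ of these, and $H(\bu)\asymp U^m$.

\subsection{Cauchy's inequality}
Cross products with the standard basis give two non-parallel vectors of norm
$O(U)$ orthogonal to $\bu$. By Lemma~\ref{l:ht}(2) and (3), $\bu$ is therefore
orthogonal to $O(W^{2m}/U^m)$ points $\ell\in\mathbb P^2(K)$ of height $O(W^m)$. By
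Lemma~\ref{l:ht}(1), each $\ell$ has $O(1)$ representatives of type $(\fr r',W)$.
Hence $B\ll(UW)^{2m}$, and we may assume that $\vartheta<1$.

Fix a smooth $\Phi\ge0$, compactly supported in $(0,\infty)$, such that
$\Phi(H(\bv)/W^m)=1$ for all $\bv$ of type $(\fr r',W)$. Then
\[
|B|^2\ll W^{3m}\sum_{\ell\in\mathbb P^2(K)}\Phi\Big(\frac{H(\ell)}{W^m}\Big)
\Big|\sum_{\bu\cdot\ell=0}\alpha(\bu)\Big|^2.
\]
Expand the square. Each $\bu_1$ is parallel to $O(1)$ vectors $\bu_2$, so the
parallel pairs contribute $O(U^{2m}W^{2m})$ to the sum over $\ell$. Any other pair
determines $\ell=[\bu_1\times\bu_2]$. Thus
\begin{equation}\label{e:cauchy}
|B|^2\ll\vartheta(UW)^{4m}+W^{3m}|S_1|,\qquad
S_1=\sum_{\bu_1\times\bu_2\ne0}\alpha(\bu_1)\overline{\alpha(\bu_2)}\,
\Phi\Big(\frac{H(\bu_1\times\bu_2)}{W^m}\Big).
\end{equation}

For a non-parallel pair write
\[
\fr c(\bu_1\times\bu_2)=\fr r^2\fr g,\qquad
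p=\frac{P(\bu_1\times\bu_2)}{U^{2m}}\ll1,\qquad Q=\frac{U^{2m}}{W^m\N\fr r^2}.
\]
The ideal $\fr g$ is integral, and the argument of $\Phi$ is $pQ/\N\fr g$. By
M\"obius inversion,
\begin{equation}\label{e:mob}
\Phi\Big(\frac{pQ}{\N\fr g}\Big)=\sum_{\fr d\fr e\mid\fr g}\mu_K(\fr e)\,
\Phi\Big(\frac{pQ}{\N\fr d}\Big).
\end{equation}

\subsection{Discarding atypical pairs}

\begin{lemma}\label{l:pairs}
Let $T>0$, let $0<\sigma\ll1$, and let $\fr k$ be an integral ideal. The number of
non-parallel pairs with $H(\bu_1\times\bu_2)\le T$, $p\le\sigma$ and
$\fr k\mid\fr g$ is $O(\sigma^{1/m}U^{4m}T/\N\fr k)$.
\end{lemma}

\begin{proof}
Fix $\ell=[\bu_1\times\bu_2]$. By Lemma~\ref{l:ht}(2) there are
$O(U^{2m}/H(\ell))$ choices for $\bu_1$. The vector $\by=\bu_1\times\bu_2$ lies in
$\fr k\fr r^2\OO^3$ and has $\|\by\|\ll U^2$, and $|\by|_w\le\sigma^{1/m}U^2$ for
some $w$. Lemma~\ref{l:ht}(1) leaves $O(\sigma^{1/m}U^{2m}/(H(\ell)\N\fr k))$
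choices for $\by$. Together $\bu_1$ and $\by$ determine $\bu_2$ modulo $K\bu_1$,
and so up to $O(1)$ choices. Finally, $\sum_{H(\ell)\le T}H(\ell)^{-2}\ll T$ by
Lemma~\ref{l:ht}(3).
\end{proof}

Insert \eqref{e:mob} into $S_1$, and put $\fr k=\fr g\fr d^{-1}$. A non-zero term
has $\fr e\mid\fr k$, $H(\bu_1\times\bu_2)\ll W^m/\N\fr k$ and
$\N\fr d\asymp pQ$. Let $1\le E\le1/\vartheta$ be a parameter. By
Lemma~\ref{l:pairs}, the terms with $\N\fr e>E$ contribute
\[
\ll U^{4m}W^m\sum_{\N\fr k>E}\frac{\tau(\fr k)}{\N\fr k^2}\ll E^{-1/2}U^{4m}W^m.
\]
The terms with $\N\fr d\le Q/E$ have $p\ll1/E$, so they contribute
$O(E^{-1/m}U^{4m}W^m)$. Hence
\begin{equation}\label{e:s2}
S_1=S_2+O(E^{-1/2m}U^{4m}W^m),
\end{equation}
where
\[
S_2=\sum_{Q/E<\N\fr d\ll Q}\ \sum_{\N\fr e\le E}\mu_K(\fr e)
\sum_{\bu_1\times\bu_2\in\fr d\fr e\fr r^2\OO^3}
\alpha(\bu_1)\overline{\alpha(\bu_2)}\,\Phi\Big(\frac{pQ}{\N\fr d}\Big).
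\]
Parallel pairs have been restored here, at no cost because $\Phi(0)=0$.

\subsection{Separating the variables}
The quantity $p^2$ is a fixed polynomial in the real coordinates of $\bu_1/U$ and
$\bu_2/U$, and $\Phi$ vanishes near $0$. So $\Phi(pQ/\N\fr d)$ is a smooth function
of these $6m$ coordinates, and its derivatives of order at most $j$ are
$O(E^{2j})$ on bounded sets. Take $j=6m+3$, insert a fixed cutoff, and apply
Fourier inversion. Each ideal $\fr q=\fr d\fr e$ arises $O(E)$ times, so
\begin{equation}\label{e:sep}
S_2\ll E^{2j+1}\iint\sum_{Q/E<\N\fr q\ll QE}|T(\fr q)|\,
\frac{d\bz_1\,d\bz_2}{(1+\|\bz_1\|+\|\bz_2\|)^j},
\end{equation}
where
\[
T(\fr q)=\sum_{\bu_1\times\bu_2\in\fr q\fr r^2\OO^3}\alpha_1(\bu_1)\overline{\alpha_2(\bu_2)},
\qquad\alpha_i(\bu)=\alpha(\bu)e(\langle\bz_i,\bu\rangle/U).
\]

Both vectors have content $\fr r$. The condition in $T(\fr q)$ therefore says that
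$\bu_1\equiv\lambda\bu_2\bmod\fr q\fr r$ for some $\lambda\in(\OO/\fr q)^\times$,
and this $\lambda$ is unique. Let $\Gamma\subset K^3$ be the $\OO$-module dual to
$\fr r\OO^3$ under $\langle\cdot,\cdot\rangle$. Orthogonality of characters gives
\[
|T(\fr q)|=\frac1{\N\fr q^3}\Big|\sum_\lambda\sum_{\bg\in\fr q^{-1}\Gamma/\Gamma}
\widehat\alpha_1(\bg)\overline{\widehat\alpha_2(\lambda\bg)}\Big|
\le\frac1{\N\fr q^2}\sum_{i=1,2}\ \sum_{\bg\in\fr q^{-1}\Gamma/\Gamma}|\widehat\alpha_i(\bg)|^2.
\]
For $\bg\in K^3/\Gamma$, let $n(\bg)$ be the norm of its annihilator in $\OO$. A
given $\bg$ occurs for $O(QE/n(\bg))$ of our moduli. Consequently
\begin{equation}\label{e:sigma}
\sum_{\fr q}|T(\fr q)|\ll\frac{E^3}Q(\Sigma_1+\Sigma_2),\qquad
\Sigma_i=\sum_{n(\bg)\ll QE}\frac{|\widehat\alpha_i(\bg)|^2}{n(\bg)}.
\end{equation}
Note that $(QE)^{1/m}/U\ll EU/W\le1$.

\subsection{The large sieve}

\begin{lemma}\label{l:space}
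Let $1\le R\ll U^m$, and let $\mathcal G$ be the set of $\bg\in K^3/\Gamma$ with
$R<n(\bg)\le2R$. Each $\bg'\in\mathcal G$ lies within distance $1/U$ of
$O(1+R^{1+1/m}/U)$ points of $\mathcal G$.
\end{lemma}

\begin{proof}
Lift $\bg'$ to $K^3$, and lift each nearby $\bg\in\mathcal G$ so that
$\|\bg-\bg'\|\le1/U$. By Minkowski's theorem, the annihilator of $\bg$ contains an
element $q\ne0$ with $\|q\|\ll R^{1/m}$. The vector $\by=q(\bg-\bg')$ belongs to
the lattice $\Lambda=\Gamma+\OO\bg'$, and $\|\by\|\le r$ for some
$r\asymp R^{1/m}/U\ll1$.

Since $\by\equiv-q\bg'\bmod\Gamma$, the vector $\by$ determines $q$ modulo the
annihilator of $\bg'$. By Lemma~\ref{l:lat}(1) this leaves $O(1)$ choices for $q$,
and hence for $\bg$. It suffices to bound the number $Z$ of points of $\Lambda$ of
norm at most $r$.

If $Z>1$, then some integer multiple $\by_1$ of such a point has
$3r\le\|\by_1\|\le4r$. The balls of radius $r$ about $i\by_1$, for integers
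$0\le i\le1/r$, are disjoint, and each contains $Z$ points of $\Lambda$. They all
lie in a ball of bounded radius. That ball contains $O(R)$ points of $\Lambda$,
because $[\Lambda:\Gamma]\le2R$. Thus $Z\ll Rr$.
\end{proof}

The large sieve in several variables~\cite{Hu} states that
$\sum|\widehat\alpha_i(\bg)|^2\ll U^{3m}\sum_\bu|\alpha_i(\bu)|^2$ when $\bg$ runs
over a $1/U$-separated subset of $K_\infty^3/\Gamma$. By Lemma~\ref{l:space} and
greedy colouring, $\mathcal G$ is a union of $O(1+R^{1+1/m}/U)$ such subsets. Let
$R_0\ge1$. Summing over dyadic $R$, we see that the terms of $\Sigma_i$ with
$n(\bg)>R_0$ contribute
\[
\ll U^{6m}\Big(\frac1{R_0}+\frac{(QE)^{1/m}}U\Big)\ll U^{6m}(R_0^{-1}+E\vartheta).
\]

If $n(\bg)\le R_0$, then $\bg\in q^{-1}\OO^3$ for some integer $q\ll R_0$. Hence
$\widehat\alpha_i(\bg)\ll\vartheta R_0(1+\|\bz_i\|)U^{3m}$. The sum of $1/n(\bg)$
over these points is at most $\sum_{\N\fr n\le R_0}\N\fr n^2\ll R_0^3$. Therefore
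\begin{equation}\label{e:ls}
\Sigma_i\ll U^{6m}(1+\|\bz_i\|)^2\big(R_0^5\vartheta^2+R_0^{-1}+E\vartheta\big).
\end{equation}

\subsection{Completion of the proof}
Take $R_0=\vartheta^{-1/3}$, and insert \eqref{e:ls} and \eqref{e:sigma} into
\eqref{e:sep}. The integral converges because $j>6m+2$. Since
$U^{6m}/Q\asymp U^{4m}W^m$, we obtain
\[
S_2\ll E^{2j+5}\vartheta^{1/3}U^{4m}W^m.
\]
Choose $E$ so that $E^{2j+5}=\vartheta^{-1/6}$. Then \eqref{e:s2} gives
$S_1\ll\vartheta^{2c}U^{4m}W^m$ with $c=1/(24m(2j+5))$. By \eqref{e:cauchy} we have
$B\ll\vartheta^c(UW)^{2m}$, which is Theorem~\ref{t:bil}. \qed

\end{document}
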